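\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\p}{\partial}
\newcommand{\Lb}{\underline L}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Nonlinear stability of the BTZ black hole and of its Cauchy horizon}
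\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Einstein equations; BTZ black hole; reflecting boundary conditions; exponential stability; strong cosmic censorship}
\subjclass[2020]{35Q76, 35L60, 35B40, 83C57, 83C75}

\begin{abstract}
We study the Einstein--scalar field equations in $2+1$ dimensions with a negative cosmological constant and reflecting boundary conditions, without symmetry assumptions. Small perturbations of any subextremal BTZ black hole are shown to converge exponentially to a nearby BTZ black hole. If the horizon radii satisfy $2r_-/(r_+-r_-)>N+\frac12$ for an integer $N\ge4$, every such perturbation extends across its Cauchy horizon as a solution whose metric and scalar field gradient lie in $H^N_{\rm loc}$. Hence the $C^2$ formulation of strong cosmic censorship fails on an open set of smooth initial data when $r_-/r_+>9/13$, and each $C^m$ formulation fails sufficiently close to extremality. This confirms, for the nonlinear equations, a prediction of Dias, Reall and Santos.
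\end{abstract}

\maketitle

\section{Introduction}

This paper proves that the black holes of Ba\~nados, Teitelboim and Zanelli (BTZ) are nonlinearly stable, and that the rapidly rotating ones violate strong cosmic censorship. For all initial data near those of such a rotating black hole, the solution continues as a classical solution through a Cauchy horizon.

We consider a three-dimensional Lorentzian metric $g$ and a real function $\phi$ with
\begin{equation}\label{eq:E}
\operatorname{Ric}(g)=-2g+d\phi\otimes d\phi,\qquad \Box_g\phi=0 .
\end{equation}
For $|r_-|<r_+$, the BTZ solution \cite{BTZ,BHTZ} has $\phi=0$ and, in coordinates that cross the event horizon,
\begin{equation}\label{eq:BTZ}
g_B=\Big(\frac{d\rho}{2\rho}-ds\Big)^2+\frac{d\sigma^2-ds^2}{\rho},\qquad
s=r_+t+r_-\theta,\quad \sigma=r_-t+r_+\theta .
\end{equation}
Here $\theta\in\mathbb S^1=\RR/2\pi\mathbb Z$, and the area radius is given by $r^2=r_-^2+(r_+^2-r_-^2)/\rho$. Conformal infinity is $\cI=\{\rho=0\}$ and the event horizon is $\{\rho=1\}$. For $r_-\ne0$ there is a Cauchy horizon at $\rho=\infty$. At infinity we require
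\begin{equation}\label{eq:BC}
g=\frac{d\rho^2}{4\rho^2}+\frac{\bar g}{\rho},\qquad \phi=\rho\bar\phi ,
\end{equation}
where $\bar g$ and $\bar\phi$ are smooth up to $\cI$ and $\bar g$ induces a Lorentzian metric on $\cI$. That metric is locally conformally flat because $\cI$ is two-dimensional. Thus \eqref{eq:BC} combines the conditions of Brown and Henneaux \cite{BH} for $g$ with the Dirichlet condition for $\phi$.

Strong cosmic censorship asserts that the development of generic initial data cannot be extended; see \cite{VdM} for a survey. Inside perturbed Kerr black holes the metric extends continuously \cite{DL}, while \cite{Gu,LS} establish the formation of a singularity at the Cauchy horizon. For a positive cosmological constant, the regularity of linear waves at the Cauchy horizon is governed by their exterior decay rate \cite{HV}. Numerically computed rates point to a violation for nearly extremal charged black holes \cite{CCDHJ}. The nonlinear extension theorem of \cite{CGNS} for that problem assumes spherical symmetry and a decay rate along the event horizon.

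On BTZ with $r_->0$, the linear wave equation has two families of quasinormal modes, with slowest decay rates $2(r_+-r_-)$ and $2(r_++r_-)$, see \cite{BSS}. Dias, Reall and Santos \cite{DRS} discovered that the slow family produces no singularity at the Cauchy horizon, because its frequencies coincide with certain frequencies of the interior. They found that linear waves are $C^m$ there if
\begin{equation}\label{eq:beta}
\beta:=\frac{2r_-}{r_+-r_-}
\end{equation}
exceeds $m$, and they expected the resulting violation to persist nonlinearly. Pandya and Pretorius \cite{PP} gave numerical evidence for this with rotationally symmetric metrics. However, an exact coincidence of frequencies might be destroyed by backreaction, and Emparan and Toma\v sevi\'c \cite{ET} argue that quantum backreaction does restore censorship. Theorem~\ref{thm:CH} shows that classical backreaction does not, as soon as $\beta>9/2$.

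A prerequisite is the stability of the exterior, which is Theorem~\ref{thm:ext}. Under reflecting boundary conditions, asymptotically anti-de Sitter black holes in $3+1$ dimensions are known to be stable in spherical \cite{HS} and toroidal \cite{DW} symmetry. Without symmetry, a quasilinear model equation on Schwarzschild--AdS exhibits weak turbulence \cite{KM}. In $2+1$ dimensions the Cauchy problem is discussed in \cite{CCQW}, and weak cosmic censorship for \eqref{eq:E} is proved in \cite{Ci} for circularly symmetric, nonrotating solutions. We know of no earlier proof of either of our theorems.

The proof has three parts. First, gravity in three dimensions is described by a connection which is flat in vacuum \cite{AT,Wi}. In a radial gauge, as used for vacuum solutions in \cite{Ba}, the geometry is obtained from the matter by ordinary differential equations starting at $\cI$. The final black hole is determined by a holonomy of the initial data.

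Second, the matter equations become a symmetric hyperbolic system of Maxwell type, in which $\cI$ is a regular axis. We combine a red-shift energy estimate (cf.\ \cite{DR}) with the method of images (cf.\ \cite{LO}). This gives decay, and it also gives the nonlinear substitute for the coincidence of frequencies. All terms that decay at a rate below $2(r_++r_-)$, including those generated by interactions, are \emph{polynomial} in the Poincar\'e coordinate that vanishes on the Cauchy horizon (Proposition~\ref{prop:exp}). The mechanism resembles the defocusing of waves near a closed null geodesic described in \cite{MTY}.

Third, these polynomials define an approximate solution on both sides of the Cauchy horizon. We correct it to an exact one, using a frame reduction of the kind in \cite{Fr} and a positivity argument as in \cite{Fs}. As in \cite{HV}, we modify the equations behind the region of interest.

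Section~\ref{sec:set} contains the reduced equations and the main results. The exterior estimates are derived in Section~\ref{sec:est}. In Section~\ref{sec:main} we prove the expansion and both theorems. We postpone the local theory to Section~\ref{sec:aux} and the construction near the Cauchy horizon to Section~\ref{sec:int}.

\section{Setting of the Problem and Main Results}\label{sec:set}

Fix $\rho_0>1$ and reference parameters $0\le r_-^\circ<r_+^\circ$. All constants may depend on them. Let $\Sigma=\mathbb S^1\times[0,\rho_0]$. An initial data set consists of a metric $h$, a second fundamental form $K$, and the value $\phi_0$ and normal derivative $\phi_1$ of the scalar field, subject to
\begin{equation}\label{eq:con}
R(h)+(\tr K)^2-|K|^2=-2+\phi_1^2+|d\phi_0|^2,\qquad \dv K-d\tr K=\phi_1\,d\phi_0 .
\end{equation}
In accordance with \eqref{eq:BC} we assume
\begin{equation}\label{eq:data}
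h=\frac{d\rho^2}{4\rho^2}+\frac{\bar h}{\rho},\qquad K=\rho^{-1/2}\bar K,\qquad \phi_0=\rho\bar\phi_0,\qquad \phi_1=\rho^{3/2}\bar\phi_1,
\end{equation}
with the barred fields smooth on $\Sigma$. The slice $t=0$ of the reference black hole carries such data $(h^\circ,K^\circ,0,0)$. Our smallness assumption is
\begin{equation}\label{eq:small}
\|(\bar h-\bar h^\circ,\bar K-\bar K^\circ,\bar\phi_0,\bar\phi_1)\|_{C^{12}(\Sigma)}\le\varepsilon .
\end{equation}

\subsection{Frame equations}
Indices $i,j,l,m\in\{0,1,2\}$ and $A,B\in\{0,1\}$ are moved with $\eta=\operatorname{diag}(-1,1,1)$. Consider a coframe $E^i$ with dual frame $E_i$, connection forms $\Omega^{ij}=-\Omega^{ji}$ with covariant exterior derivative $D$, and a one-form $p=p_iE^i$. Write $Dp_i=p_{i;j}E^j$ and set
\begin{equation}\label{eq:def}
\begin{gathered}
\cT^i=DE^i,\qquad \cR^{ij}=d\Omega^{ij}+\Omega^i{}_l\wedge\Omega^{lj}+E^i\wedge E^j-Q^{ij},\qquad \cC=Dp_i\wedge E^i,\\
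\cW=\eta^{ij}p_{i;j},\qquad\text{where}\quad Q^{ij}=p^i\,p\wedge E^j+p^jE^i\wedge p-\tfrac12|p|^2E^i\wedge E^j .
\end{gathered}
\end{equation}
In three dimensions the Ricci tensor determines the curvature. Hence $\cT,\cR,\cC,\cW$ vanish if and only if $\Omega$ is the Levi-Civita connection of $g=\eta_{ij}E^iE^j$, locally $p=d\phi$, and \eqref{eq:E} holds.

To remove the singularity at $\cI$, we put $\zeta=\sqrt\rho$ and
\begin{equation}\label{eq:reg}
E^A=\frac{e^A}\zeta,\quad E^2=\frac{d\zeta}\zeta+b,\quad \Omega^{A2}=-\frac{e^A}\zeta+\zeta k^A,\quad \Omega^{AB}=\omega^{AB},\quad p_A=\zeta^3P_A,\quad p_2=\rho\chi .
\end{equation}
With $\omega=\omega^{01}$, the unknowns are the one-forms $\cA=(e^A,k^A,\omega,b)$ and the functions $P_A,\chi$. They are to be smooth in $(t,\theta,\rho)$ up to $\rho=0$. Let $n=\frac12d\rho+\rho b$ and $P=P_Ae^A$, so that $E^2=n/\rho$ and $p=\rho P+\chi n$. Let $(e_0,e_1,e_2)$ be dual to $(e^0,e^1,n)$. The metric \eqref{eq:BTZ} corresponds to
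\[
\cA_B:\qquad e^0=ds,\quad e^1=d\sigma,\quad k^A=0,\quad \omega=-d\sigma,\quad b=-ds .
\]
For $\bar\cT^A=\zeta\cT^A$, $\bar\cT^2=\cT^2$, $\bar\cR^{AB}=\cR^{AB}$ and $\bar\cR^A=\zeta^{-1}(\cR^{A2}+\cT^A)$, substitution gives
\begin{equation}\label{eq:str}
\begin{aligned}
\bar\cT^A&=de^A+\omega^A{}_B\wedge e^B+b\wedge e^A+k^A\wedge n,\qquad \bar\cT^2=db-k_A\wedge e^A,\\
\bar\cR^{01}&=d\omega+e^0\wedge k^1+k^0\wedge e^1-\rho k^0\wedge k^1\\
&\qquad-\tfrac\rho2(\rho|P|^2-\chi^2)e^0\wedge e^1-\rho\chi\,n\wedge(P^0e^1-P^1e^0),\\
\bar\cR^A&=dk^A+\omega^A{}_B\wedge k^B-b\wedge k^A\\
&\qquad-\big(\rho P^AP+\tfrac12(\chi^2-\rho|P|^2)e^A\big)\wedge n-\rho\chi\,e^A\wedge P ,
\end{aligned}
\end{equation}
where $|P|^2=P_AP^A$. With $\Pi_A=dP_A-3P_Ab-P_B\omega^B{}_A+\chi k_A$ and $\Xi=d\chi-2\chi b-\rho P_Ak^A$, we also find
\begin{equation}\label{eq:dp}
\begin{gathered}
p_{A;B}=\rho^2\Pi_A(e_B)-\rho\chi\eta_{AB},\qquad p_{2;2}=\rho^2\Xi(e_2)+2\rho\chi,\\
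p_{2;A}-p_{A;2}=\zeta^3\big(\Xi(e_A)-\rho\Pi_A(e_2)-2P_A\big).
\end{gathered}
\end{equation}

\subsection{Initial values and gauge}
On $\Sigma$ take $E^0=0$ and the $h$-orthonormal coframe in which $E^1$ is a positive multiple of $d\theta$ and $E^2(\p_\rho)>0$. Let $\Omega^{12}$ be its Levi-Civita form and let $p_0=\phi_1$. For $i=1,2$ let $\Omega^{0i}=K(E_i,\cdot)$ and $p_i=E_i\phi_0$. By \eqref{eq:data}, these fields have the form \eqref{eq:reg} with smooth $\cA,P_A,\chi$. Indeed, $\omega=\bar K(e_1,\cdot)$ and $k^0=\bar K(e_2,\cdot)$, and $k^1$ is determined by $\bar\cT^1=\bar\cT^2=0$. The Gauss--Codazzi equations \eqref{eq:con} say that $\bar\cR=0$ on $\Sigma$. Finally we apply the constant boost with velocity $r_-^\circ/r_+^\circ$ in the $01$-plane, which for the reference data produces the pull-back of $\cA_B$. Denote the resulting forms on $\Sigma$ by $\cA^{(0)}$.

The pull-backs of \eqref{eq:str} to $\cI$ contain no matter terms. They vanish exactly when the two $\mathfrak{sl}_2(\RR)$-connections
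\[
\mathfrak a^\pm=\frac12\begin{pmatrix}b\pm\omega&2(e^0\pm e^1)\\ -(k^0\mp k^1)&-(b\pm\omega)\end{pmatrix}
\]
are flat. For $\cA_B$ their holonomies around $\mathbb S^1$ have traces $2\cosh\pi(r_+\pm r_-)>2$. We \emph{define} $r_\pm=r_\pm^\circ+O(\varepsilon)$ by requiring that $\cA^{(0)}$ has these traces. From now on $g_B,\cA_B,s,\sigma,\beta$ refer to these parameters. After a reflection in $\theta$ we may assume $r_-\ge0$. We write
\[
a_\pm=r_+\pm r_- .
\]

Nearby hyperbolic elements of $SL_2(\RR)$ with equal traces are conjugate by an element near the identity. So on the circle $\Sigma\cap\cI$ the connections of $\cA^{(0)}$ are gauge transforms of those of $\cA_B$ by maps $\exp\xi^\pm(\theta)$, with $\xi^\pm=O(\varepsilon)$. Fix a smooth $\varsigma$ with $\varsigma(t)=1$ for $t\le\frac12$ and $\varsigma(t)=0$ for $t\ge1$, and put $G_\pm=\exp(\varsigma(t)\xi^\pm(\theta))$. Our gauge is
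\begin{equation}\label{eq:gauge}
\cA(\p_\rho)=\varsigma(t)\cA^{(0)}(\p_\rho),\qquad \mathfrak a^\pm=G_\pm^{-1}\mathfrak a_B^\pm G_\pm+G_\pm^{-1}dG_\pm\quad\text{on }\cI .
\end{equation}

\subsection{The reduced system}
We solve
\begin{gather}
\iota_{\p_\rho}\bar\cT=0,\qquad \iota_{\p_\rho}\bar\cR=0,\label{eq:rad}\\
\Pi_0(e_0)-\Pi_1(e_1)=\Xi(e_2),\qquad \Pi_1(e_0)=\Pi_0(e_1),\qquad \Xi(e_0)=\rho\Pi_0(e_2)+2P_0 .\label{eq:mat}
\end{gather}
By \eqref{eq:dp}, the second line means $\cW=0$ and $p_{i;0}=p_{0;i}$.

Write $\rho=|y|^2$ with $y$ in the closed disc $B\subset\RR^2$ of radius $\sqrt{\rho_0}$, and let
\[
q=(q_0,q_1,\chi),\qquad q_A=yP_A .
\]
Smoothness of $P_A,\chi$ in $\rho$ is equivalent to smoothness of the $O(2)$-equivariant field $q$ in $y$. Since $e_A\rho=-2\rho b(e_A)$ and $2\rho\p_\rho=y\cdot\nabla_y$, the $e_A$ become smooth vector fields in $(t,\theta,y)$. On radial functions $ye_2$ acts as
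\[
\tilde\nabla=(1-\rho b(e_2))\nabla_y+y(e_2^t\p_t+e_2^\theta\p_\theta),
\]
and $\rho e_2P_0+2P_0=\tilde\nabla\cdot q_0+2b(e_2)\,y\cdot q_0$. Multiplying the first two equations of \eqref{eq:mat} by $y$, we obtain the symmetric hyperbolic system
\begin{equation}\label{eq:hyp}
\big(e_0q_0-e_1q_1-\tilde\nabla\chi,\ \ e_0q_1-e_1q_0,\ \ e_0\chi-\tilde\nabla\cdot q_0\big)=H(y,\cA)\,q
\end{equation}
with a smooth matrix $H$. In \eqref{eq:str} the matter enters only through $\chi^2$, $\rho P_AP_B=q_A\cdot q_B$ and $\rho\chi P_A=\chi\,y\cdot q_A$. Hence \eqref{eq:rad} is a regular \emph{linear} system of ordinary differential equations in $\rho$ for $\cA(\p_t)$ and $\cA(\p_\theta)$, in which $q$ appears quadratically. Together with \eqref{eq:gauge}, it determines $\cA$ from $q$ at each time.

With $\p=(\p_t,\p_\theta,\nabla_y)$ we use the following norms at a fixed time:
\[
|f|_j=\sum_{|\kappa|\le j}\|\p^\kappa f\|_{L^\infty(\mathbb S^1\times B)},\qquad \|f\|_N=\sum_{|\kappa|\le N}\|\p^\kappa f\|_{L^2(\mathbb S^1\times B)} .
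\]
Let $N'=\lfloor(N+1)/2\rfloor$. For $t\ge1$ we have $\cA(\p_\rho)=0$ and $b=-ds$, and Lemma~\ref{lem:rad} gives
\begin{equation}\label{eq:A}
|\cA-\cA_B|_j\le C|q|_j^2,\qquad \|\cA-\cA_B\|_N\le C|q|_{N'}\|q\|_N .
\end{equation}
Here $C$ depends on the order and on a bound for $|q|_j$, respectively $|q|_{N'}$. The next result is proved in Section~\ref{sec:aux}.

\begin{prop}[Local well-posedness]\label{prop:loc}
There is $\delta_0>0$ such that, for small $\varepsilon$, the system \eqref{eq:gauge}--\eqref{eq:mat} has a unique smooth solution on $0\le t\le2$ with the given initial values. It satisfies $\|q\|_{10}\le C\varepsilon$ there, and it continues smoothly as long as $\|q\|_{10}\le\delta_0$. It defines a solution of \eqref{eq:E} and \eqref{eq:BC} with the given data. Every other such solution is isometric to it near $\Sigma$.
\end{prop}

We can now state the main results, which are proved in Section~\ref{sec:main}.

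\begin{thm}\label{thm:ext}
Let $0\le r_-^\circ<r_+^\circ$ and $\rho_0>1$. If $\varepsilon$ is sufficiently small, then for all data satisfying \eqref{eq:con}--\eqref{eq:small} the solution exists and is smooth for all $t\ge0$ and $\rho\le\rho_0$. For every $0<\gamma<2(r_+-r_-)$ and every multi-index $\kappa$,
\[
|\p_{t,\theta,\rho}^\kappa\bar\phi|\le Ce^{-\gamma t},\qquad |\p_{t,\theta,\rho}^\kappa(\bar g-\bar g_B)|\le Ce^{-2\gamma t}.
\]
The constant depends on $\gamma$, $\kappa$ and the data, and it is $O(\varepsilon)$ for $|\kappa|\le2$.
\end{thm}

\begin{thm}\label{thm:CH}
Assume in addition that $\beta>N+\frac12$ for an integer $N\ge4$, and let $1<\rho_1<\rho_0$. Then the region $\{\rho<\rho_1\}$ of this solution extends to a solution $(\cM,g,\phi)$ of \eqref{eq:E} with
\[
g,\ d\phi\in H^N_{\rm loc}\subset C^{N-2}
\]
and the following properties. Let $\cD$ be the set of points of $\cM$ from which every past-inextendible causal curve reaches $\Sigma$ or $\cI$.
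\begin{enumerate}
\item[(a)] $\cD$ contains $\{\rho<\rho_1\}$, and timelike curves of finite length lead from this region into the interior of $\cM\setminus\cD$.
\item[(b)] Every point of the Cauchy horizon $\p\cD$ has all of $\cI$ in the closure of its past.
\end{enumerate}
\end{thm}

\begin{rem}
In a globally hyperbolic development, the causal past of a point meets $\cI$ in a compact set. By (b), the points of $\p\cD$ therefore lie in no development, however the data are continued beyond $\rho_0$. The slice $\Sigma$ is part of a Cauchy surface of the two-ended BTZ spacetime, so the theorem applies to all nearby data of the class \eqref{eq:data} on that surface. The condition on $\beta$ is open, and for $N=4$ it reads $r_-/r_+>9/13$.

The derivative of the profile $|x|^\beta$ predicted by \cite{DRS} lies in $H^N_{\rm loc}$ for $\beta>N+\frac12$, and in general only then. Thus our hypothesis matches the linear theory on the Sobolev scale. We do not prove a converse, and we construct only the part of the Cauchy horizon near timelike infinity.
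\end{rem}

\begin{rem}
The admissible data contain two free functions. Take $\cA(\p_\rho)=0$, the reference values of $\cA(\p_\theta)$ at $\rho=0$, and arbitrary small smooth $\bar\phi_0$ and $P_0$ on $\Sigma$. The relation $d\phi_0=\rho P+\chi n$ expresses $\chi$ and $P_1$ through these functions and $\cA(\p_\theta)$. Then \eqref{eq:rad} is a regular ordinary differential equation for $\cA(\p_\theta)$. After a boost that makes $e^0$ vanish on $\Sigma$, its solution gives data satisfying \eqref{eq:con} and \eqref{eq:data}.
\end{rem}

\section{Energy and Decay Estimates}\label{sec:est}

In this section we consider a solution on $[0,t_*]$ with $t_*\ge2$ and $\|q\|_{10}\le\delta_0$. No constant depends on $t_*$.

\begin{prop}[Energy inequality]\label{prop:en}
For $N\ge10$ and $1\le t\le t_*$,
\[
\|q(t)\|_N^2\le C\|q(1)\|_N^2+C\int_1^t|q|_{N'}^2\|q\|_N^2\,dt',
\]
where $C$ depends on $N$ and on a bound for $|q|_{N'}$.
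\end{prop}

\begin{proof}
For $\cA=\cA_B$ we have $e_0=\p_s+y\cdot\nabla_y$ and $e_1=\p_\sigma$, and \eqref{eq:hyp} reads
\[
\mathcal Lq:=\big((e_0+1)q_0-\p_\sigma q_1-\nabla_y\chi,\ \ (e_0+1)q_1-\p_\sigma q_0,\ \ (e_0+2)\chi-\dv_yq_0\big)=0 .
\]
The coefficient of $\p_t$ is positive definite because $r_+>r_-$. The normal coefficient on $\p B$ has eigenvalues at least $\sqrt{\rho_0}-1>0$. Both properties persist for $\cA$ near $\cA_B$, and we choose $\delta_0$ accordingly. Since $e_0$ has divergence $2$, the expression $2q\cdot\mathcal Lq$ is a divergence plus $2\chi^2$. Moreover, $\p_t$ and $\p_\theta$ commute with $\mathcal L$, while $\p_y^\kappa\mathcal L=(\mathcal L+|\kappa|)\p_y^\kappa$.

Apply $\p^\kappa$ with $|\kappa|\le N$ to \eqref{eq:hyp}, multiply by $\p^\kappa q$ and integrate. The flux through $\p B$ and the zeroth order terms coming from $\mathcal L$ have the favourable sign. Let $F$ stand for the difference between a coefficient and its value at $\cA_B$. The remaining terms pair $\p^\kappa q$ with products $\p^{\kappa_1}F\,\p^{\kappa_2}q$, where $|\kappa_1|,|\kappa_2|\le N$ and $|\kappa_1|+|\kappa_2|\le N+1$. One of the two orders is at most $N'$. By \eqref{eq:A}, each product is bounded in $L^2$ by $C|q|_{N'}^2\|q\|_N$.
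\end{proof}

\begin{prop}[Decay inequality]\label{prop:dec}
For $N\ge10$ and $0<\gamma<2a_-$,
\[
\sup_{[1,t_*]}e^{\gamma t}|q|_{N-4}\le C\sup_{[1,2]}\|q\|_N+C\sup_{[1,t_*]}e^{\gamma t}|q|_{N'}^2\|q\|_N ,
\]
where $C$ depends on $N$, $\gamma$ and a bound for $\|q\|_N$.
\end{prop}

For the proof we pass to the covering space $\theta\in\RR$ and use the Poincar\'e coordinates
\begin{equation}\label{eq:poin}
u=-e^{-a_-(t-\theta)},\qquad v=-e^{-a_+(t+\theta)},\qquad Y=\sqrt{uv}\,y,\qquad z=|Y|,\qquad \varrho=z^2 .
\end{equation}
Let $f^u=|u|(e^0-e^1)$ and $f^v=|v|(e^0+e^1)$. For $t\ge1$ these are combinations of $du$ and $dv$, and we write $f^u=f^u_u\,du+f^u_v\,dv$, and likewise for $f^v$. For $\cA_B$ the matrix $f$ is the identity. With
\[
\psi=\frac{\bar\phi}{uv},\qquad X=\frac{\chi}{uv},\qquad P_u=\frac{P_0-P_1}{2u^2|v|},\qquad P_v=\frac{P_0+P_1}{2|u|v^2}
\]
we have
\begin{equation}\label{eq:FG}
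g=z^{-2}(dz^2-f^uf^v),\qquad \phi=z^2\psi,\qquad d\phi=z^2(P_uf^u+P_vf^v)+Xz\,dz .
\end{equation}
The last identity is equivalent to
\begin{equation}\label{eq:P}
\psi=\int_0^1\lambda X(u,v,\lambda Y)\,d\lambda,\qquad P_uf^u+P_vf^v=\p_u\psi\,du+\p_v\psi\,dv .
\end{equation}
Equation \eqref{eq:rad} gives $2\p_\rho e^A=k^A$ and $2\p_\rho k^A=-\rho P^AP-\frac12(\chi^2-\rho|P|^2)e^A$. Therefore
\begin{equation}\label{eq:f}
8\p_\varrho^2f^u=4\varrho P_v^2f^v-X^2f^u,\qquad 8\p_\varrho^2f^v=4\varrho P_u^2f^u-X^2f^v,
\end{equation}
with $f=I$ and $\p_\varrho f=0$ at $\varrho=0$. The wave equation reads
\[
2d_{u,v}(P_uf^u-P_vf^v)+z^{-1}\p_z(Xf^u\wedge f^v)=0 .
\]
We insert \eqref{eq:P} and apply $2+z\p_z=\dv_Y(Y\,\cdot\,)$, which maps $\psi$ to $X$. With the flat wave operator $\Box=4\p_u\p_v-\Delta_Y$ of $\RR^{1+3}$, this yields
\begin{equation}\label{eq:X}
\Box X=4\dv_Y\big(\p_u(f^u_vYP_u)+\p_v(f^v_uYP_v)\big)+\Delta_Y\big((\det f-1)X\big).
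\end{equation}

To each quantity $\Phi$ we assign a \emph{type} $(\mu,\nu)$ such that $[\Phi]:=|u|^\mu|v|^\nu\Phi$ is $2\pi$-periodic in $\theta$:
\[
\begin{array}{c|ccccccc}
\Phi&X,\ \psi&P_u&P_v&f^u_u,\ f^v_v&f^u_v&f^v_u&Y\\ \hline
(\mu,\nu)&(1,1)&(2,1)&(1,2)&(0,0)&(-1,1)&(1,-1)&(-\frac12,-\frac12)
\end{array}
\]
Types add under multiplication, and $\p_u,\p_v,\nabla_Y$ add $(1,0),(0,1),(\frac12,\frac12)$. The equations above respect types.

\begin{lem}\label{lem:im}
Let $\mu>\gamma/(2a_-)$ and $\nu>\gamma/(2a_+)$. Let $\Psi$ be smooth and of type $(\mu,\nu)$ for $1\le t\le t_*$ and $y\in B$, and let it vanish near $t=1$. Then, for every $j\ge0$,
\[
\sup_{[1,t_*]}e^{\gamma t}\big|[\Psi]\big|_j\le C\sup_{[1,t_*]}e^{\gamma t}\big\|[\Box\Psi]\big\|_{j+1}.
\]
\end{lem}

\begin{proof}
The derivatives $\p_t,\p_\theta$ commute with $uv\Box$, and $\nabla_Y$ commutes with $\Box$ and satisfies $[\nabla_Y\Psi]=\nabla_y[\Psi]$. So it suffices to treat $j=0$, with the supremum on the right equal to one. Put $\mu'=\mu-\gamma/(2a_-)$ and $\nu'=\nu-\gamma/(2a_+)$. Then $e^{\gamma t}|u|^\mu|v|^\nu=|u|^{\mu'}|v|^{\nu'}$.

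Extend $G=uv\Box\Psi$ by zero to $t<1$, and by reflection and cut-off a bounded distance across $\p B$ and $t=t_*$. A partition of unity in $(\log|u|,\log|v|)$ splits $G$ into pieces $G_{il}$, $i,l\in\mathbb Z$, supported where $|u|\sim e^i$ and $|v|\sim e^l$. Their $H^1$ norms in $(t,\theta,y)$ are at most $Ce^{-i\mu'-l\nu'}$. Let $\Psi_{il}$ be the retarded solution of $\Box\Psi_{il}=G_{il}/(uv)$ in $\RR^{1+3}$.

The map $(u,v,Y)\mapsto(e^{-i}u,e^{-l}v,e^{-(i+l)/2}Y)$ preserves $uv\Box$ and is a translation in $(t,\theta)$. It moves the support of $G_{il}$ into a fixed compact set, from which only a bounded Minkowski time elapses within $\{u,v<0\}$. The standard energy estimate and $H^2(\RR^3)\subset L^\infty$ thus give
\[
|\Psi_{il}|\le Ce^{-i\mu'-l\nu'}\qquad\text{for }u,v<0 .
\]
By causality, $\Psi_{il}(u,v,Y)=0$ unless $|u|\le Ce^i$ and $|v|\le Ce^l$. Since $\rho_0>1$, past-directed causal curves cannot leave $\{y\in B\}$, and $t$ decreases along them. Hence $\Psi=\sum\Psi_{il}$ in the given region. Summing two geometric series, we get $|\Psi|\le C|u|^{-\mu'}|v|^{-\nu'}$.
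\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dec}]
By \eqref{eq:X} and \eqref{eq:A}, we have $\|[\Box X]\|_{N-2}\le C|q|_{N'}^2\|q\|_N$. Apply Lemma~\ref{lem:im} to $(1-\varsigma(t-1))X$ with $\mu=\nu=1$ and $j=N-3$. This bounds $e^{\gamma t}|\chi|_{N-3}$ by the asserted right-hand side; on $[1,2]$ we use Sobolev embedding instead. Finally, \eqref{eq:P} and \eqref{eq:A} give $|q|_{N-4}\le C|\chi|_{N-3}$.
\end{proof}

\section{Polynomial Expansion and Proofs of Theorems \ref{thm:ext} and \ref{thm:CH}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Suppose that $\|q\|_{10}+e^{a_-t}|q|_6\le\delta_0$ on $[0,t_*]$. Propositions~\ref{prop:loc} and~\ref{prop:en} and Gronwall's inequality give $\|q\|_{10}\le C\varepsilon$. Proposition~\ref{prop:dec} then gives $|q|_6\le C_\gamma\varepsilon e^{-\gamma t}$ for all $\gamma<2a_-$. For small $\varepsilon$ this improves the assumption, so the solution is global by continuity.

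Now let $N\ge10$ and assume $|q|_{N-4}\le Ce^{-a_-t}$. Since $(N+1)'\le N-4$, Proposition~\ref{prop:en} shows that $\|q\|_{N+1}$ is bounded. Proposition~\ref{prop:dec} yields $|q|_{N-3}\le Ce^{-\gamma t}$ for all $\gamma<2a_-$. By induction, all derivatives of $q$ decay at this rate. The claim follows from \eqref{eq:A} and \eqref{eq:P}, because $j$ derivatives in $\rho$ of a radial function are bounded by $2j$ derivatives in $y$.
\end{proof}

The restriction $\gamma<2a_-$ came from the condition on $\mu$ in Lemma~\ref{lem:im}. Differentiation in $u$ relaxes this condition, and we now exploit this.

Write $\Phi\in\cO(\gamma)$ if $|[\Phi]|_j\le C_je^{-\gamma t}$ for all $j$ and $t\ge1$. A \emph{polynomial} of type $(\mu,\nu)$ is a finite sum of monomials $c(v)u^jY^\kappa$ of this type, with $c$ smooth on $v<0$. The \emph{degree} of such a monomial is $2j+|\kappa|$. Since $|u|=e^{-2a_-t}e^{a_-(t+\theta)}$, we have
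\begin{equation}\label{eq:mono}
[c(v)u^jY^\kappa]=e^{-a_-(2\mu+2j+|\kappa|)t}\,\tilde c(t+\theta)\,y^\kappa
\end{equation}
with a smooth periodic $\tilde c$. Write $\Phi\in\cP(\gamma)$ if $\Phi$ is the sum of a polynomial of its type and an element of $\cO(\gamma)$.

\begin{prop}[Polynomial expansion]\label{prop:exp}
The functions $X,\psi,P_u,P_v$ and the entries of $f$ belong to $\cP(\gamma)$ for every $\gamma<2a_+$.
\end{prop}

\begin{proof}
By the proof of Theorem~\ref{thm:ext}, the components of $V=(X,\psi,P_u,P_v,f-I)$ lie in $\cO(a_-)$. Assume that they lie in $\cP(\gamma_0)$ for some $\gamma_0\ge a_-$. Let $\gamma\le\gamma_0+a_-$ and $\gamma<2a_+$, and suppose that $d:=\gamma/a_--2$ is not an integer. It suffices to show that they lie in $\cP(\gamma)$.

\smallskip
\textit{1) Nonlinear terms.} The polynomial parts of $V$ lie in $\cO(a_-)$. Hence every product of at least two components of $V$ lies in $\cP(\gamma_0+a_-)\subset\cP(\gamma)$. The class $\cP(\gamma)$ is preserved by $\p_u,\p_v,\nabla_Y$, by multiplication with $Y$, and by radial integration from $Y=0$. So \eqref{eq:f} gives $f-I\in\cP(\gamma)$, and \eqref{eq:X} gives $\Box X\in\cP(\gamma)$.

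\smallskip
\textit{2) Derivatives of high degree.} By \eqref{eq:mono}, we may assume that the polynomial part of $\Box X$ has degree less than $d-2$. Let $\Phi=\p_u^j\p_Y^\kappa X$ and $l=2j+|\kappa|$. If $l>d$, then $\Box\Phi\in\cO(\gamma)$. The type $(\mu,\nu)$ of $\Phi$ satisfies
\[
\mu=1+\frac l2>\frac\gamma{2a_-},\qquad \nu\ge1>\frac\gamma{2a_+}.
\]
Lemma~\ref{lem:im}, applied after a cut-off near $t=1$, shows that $\Phi\in\cO(\gamma)$.

\smallskip
\textit{3) Integration.} We prove $\Phi\in\cP(\gamma)$ by downward induction on $l$. Let $l<d$. By the induction hypothesis,
\[
(2u\p_u+Y\cdot\nabla_Y)\Phi=\Phi_1+R,
\]
where $R\in\cO(\gamma)$ and the polynomial $\Phi_1$ has no term of degree zero. We integrate along the curves $\lambda\mapsto(\lambda^2u,v,\lambda Y)$, $0<\lambda\le1$, on which $v$ and $y$ are constant. Locally uniformly in $v$, the function $R$ and its $\p$-derivatives are $O(|u|^{(d-l)/2})$. Hence the integral $\int_0^1R(\lambda^2u,v,\lambda Y)\,d\lambda/\lambda$ converges and belongs to $\cO(\gamma)$. It follows that $\Phi=\Phi_2+c(v,y)$ with $\Phi_2\in\cP(\gamma)$.

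As $u\to0$ along one of these curves, both $\nabla_Y\Phi$ and $\nabla_Y\Phi_2$ are $O(1+|u|^{(d-l-1)/2})=o(|u|^{-1/2})$. Since $\nabla_Yc=(uv)^{-1/2}\nabla_yc$, this forces $\nabla_yc=0$. So $c$ is a polynomial of degree zero, and $\Phi\in\cP(\gamma)$.

For $l=0$ we obtain $X\in\cP(\gamma)$. By \eqref{eq:P} and Step 1), the same holds for $\psi$, $P_u$ and $P_v$.
\end{proof}

We turn to the interior and assume $\beta>1$. On $\{v<0\}$ introduce the coordinates
\[
x=\frac{uv}{z^2},\qquad \vartheta=-\log|v|,\qquad \ell=\log z .
\]
Then $x=1/\rho$ for $u<0$, and
\begin{equation}\label{eq:in}
g_B=(d\ell+x\,d\vartheta)^2+d\vartheta\,\big(dx+x(1-x)\,d\vartheta\big).
\end{equation}
This metric has constant determinant and is smooth across the Cauchy horizon $x=0$. In these coordinates let
\[
Z=\p_\vartheta,\qquad S=\p_\ell,\qquad L=Z-xS-x(1-x)\p_x,\qquad \Lb=-\p_x,\qquad U=L+\Lb .
\]
The fields $L,\Lb$ are future-directed and null, $(U,L-\Lb,S)$ is an orthonormal frame, and $Z$ is a Killing field. Moreover,
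\begin{equation}\label{eq:caus}
g_B^{-1}(dx,dx)=-4x(1-x),\qquad g_B(Z,Z)=x .
\end{equation}
Put $c=r_-/a_+\in(\frac14,\frac12)$ and $\tau=\ell+c\vartheta$. For $x>0$ we have $\tau=\frac12\log\rho-a_-t$ and $\vartheta=a_+(t+\theta)$. Thus $(\tau,\vartheta,x)$ are coordinates on the quotient, with $\vartheta\in\RR/2\pi a_+\mathbb Z$.

Fix $1/\rho_0=x_0<x_1<x_2<1$, and set $m=\max\{2,(1-x_2)^{-1}\}$ and $T=\tau-mx$. Then
\[
g_B^{-1}(dT,dT)=1-4mc+4mx\big(1-m(1-x)\big)\le-1\qquad\text{for }0\le x\le x_2,
\]
and $\Lb T>0$. So $T$ is a time function near this interval. Late exterior times correspond to $T\to-\infty$. The following result is proved in Section~\ref{sec:int}.

\begin{prop}[Extension]\label{prop:int}
Let $N\ge4$ and $\beta>N+\frac12$. There are $\delta>0$, $T_0\in\RR$ and a solution of \eqref{eq:E} on
\[
\cS=\{-\delta<x<x_2,\ T<T_0\}
\]
with $g,d\phi\in H^N_{\rm loc}$, which equals the solution of Theorem~\ref{thm:ext} for $x\ge x_1$. The components of $g-g_B$ in the coordinates $(T,\vartheta,x)$ are $O(e^T)$.
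\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:CH}]
Take $x_1=1/\rho_1$ and $\cM=\{t\ge0,\ x>x_1\}\cup\cS$. We decrease $\delta$ and then $T_0$ as needed. In particular $T$ is a time function on $\cS$, the field $U$ is timelike with $Ux\le-\frac12$, and $e^{T_0/2}<\delta/2$.

\smallskip
\textit{1) Location of the horizon.} Past-directed causal curves cannot leave $\{\rho<\rho_1\}$ through $\rho=\rho_1$ at late times, since that surface is then spacelike. At earlier times the same holds if $\varepsilon$ is small in terms of $\rho_1-1$, which we assume. As $t$ is a time function and $\rho g$ is regular in $(t,\theta,\zeta)$, this region lies in $\cD$.

By \eqref{eq:caus}, $dx$ is timelike on $\cS\cap\{x>e^{T/2}\}$. Along a past-directed causal curve starting there, $x$ increases and $T$ decreases. So $dx$ is uniformly timelike along the curve, and the curve reaches $x>x_1$. Hence this set lies in $\cD$.

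On $\cS\cap\{x<-e^{T/2}\}$ the field $Z$ is timelike, with $Zx=0$ and $ZT=c$. Its backward integral curves stay in this set forever, so the set is disjoint from $\cD$. Therefore
\[
\p\cD\subset\cS\cap\{|x|\le e^{T/2}\}.
\]
An integral curve of $U$ that starts in $\cS\cap\{x>x_1\}$ with sufficiently negative $T$ reaches $x=-\delta/2$ after bounded length. This proves (a).

\smallskip
\textit{2) The past of a horizon point.} The set $\p\cD$ is the future Cauchy horizon in $\cS$ of the closed acausal hypersurface $\{x=x_1\}$. Each of its points therefore starts a past-inextendible null geodesic contained in $\p\cD$, see \cite[Proposition 14.53]{ON}. Along this geodesic $T\to-\infty$. Following $U$ backward from its points, we reach points with $x>x_1$ and arbitrarily large $t$.

For $t\ge1$ the curves with $\sigma$ constant and $d\zeta/ds=\zeta+\frac12$ are timelike. They join each point with large $t$ to a point of $\cI$ at a time $t-O(1)$. The induced metric on $\cI$ is a multiple of $d\theta^2-dt^2$ for $t\ge1$, so the pasts of these points exhaust $\cI$. This proves (b).

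It remains to remove the dependence of $\varepsilon$ on $\rho_1$. It suffices to carry out the construction for $\rho_1\ge(1+\rho_0)/2$, where the smallness in Step 1) is uniform. For smaller $\rho_1$ we use the same $\cM$ as for $(1+\rho_0)/2$, and we prolong the curves in (a) to the past by the timelike curves of Step 2).
\end{proof}

\section{Auxiliary Results}\label{sec:aux}

\subsection{Radial integration}

\begin{lem}\label{lem:rad}
Let $\cA$ solve \eqref{eq:gauge} and \eqref{eq:rad} for a given equivariant $q$. Then \eqref{eq:A} holds for $t\ge1$. For $0\le t\le1$ it holds with an additional constant on the right, which is $O(\varepsilon)$ for orders up to ten. The same is true if only derivatives in $\theta$ and $y$ are counted. At each time, $q\mapsto\cA$ is Lipschitz in $L^2$ on bounded subsets of $L^\infty$.
\end{lem}

\begin{proof}
For $t\ge1$ the components of $\alpha=\cA-\cA_B$ satisfy
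\[
\alpha=\mathcal J(F_1\alpha+F_2),\qquad \mathcal JF(y)=2|y|^2\int_0^1\lambda F(\lambda y)\,d\lambda,
\]
where $F_1,F_2$ are polynomials in $(y,q)$ and $F_2$ is quadratic in $q$. Let $\|\cdot\|_{(R)}$ be either the $L^2$ norm or the $L^\infty$ norm on $\mathbb S^1\times\{|y|\le R\}$. Since $y\in\RR^2$, we have $\lambda\|F(\lambda\,\cdot)\|_{(R)}\le\|F\|_{(\lambda R)}$. Hence
\[
\|\p^\kappa\mathcal JF\|_{(R)}\le2R\int_0^R\|\p^\kappa F\|_{(R')}\,dR'+C\sum_{|\kappa'|<|\kappa|}\|\p^{\kappa'}F\|_{(R)} .
\]
We argue by induction on $|\kappa|$ and treat the term $F_1\p^\kappa\alpha$ by Gronwall's inequality in $R$. This first gives the $L^\infty$ bounds. For the $L^2$ bounds, in each remaining product all factors but one carry at most $N/2$ derivatives, and we estimate these in $L^\infty$.

For $t\le1$, the gauge \eqref{eq:gauge} adds prescribed smooth terms to the coefficients and to the value at $y=0$. They are $O(\varepsilon)$ in $C^{10}$. The Lipschitz bound follows from the case $\kappa=0$ applied to a difference.
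\end{proof}

\subsection{Propagation of the constraints}\label{ss:con}
For arbitrary $C^2$ fields, the quantities \eqref{eq:def} obey the Bianchi identities
\begin{equation}\label{eq:Bi}
\begin{gathered}
D\cT^i=\cR^i{}_j\wedge E^j,\qquad D\cR^{ij}=\cT^i\wedge E^j-E^i\wedge\cT^j-DQ^{ij},\\
d\cC=-p_j\cR^j{}_i\wedge E^i-Dp_i\wedge\cT^i .
\end{gathered}
\end{equation}
Here we used $Q^i{}_j\wedge E^j=0$. Up to a fixed sign, $Q^{ij}=\epsilon^{ijl}\Theta_{lm}{*E^m}$ with $\Theta_{lm}=p_lp_m-\frac12|p|^2\eta_{lm}$. Consequently $DQ^{ij}$ is a linear combination of
\begin{equation}\label{eq:DQ}
\epsilon^{ijl}\big(p_l\cW+p^m(p_{l;m}-p_{m;l})\big)E^0\wedge E^1\wedge E^2\qquad\text{and}\qquad \epsilon^{ijl}\Theta_{lm}\,\epsilon^m{}_{i'j'}\cT^{i'}\wedge E^{j'} .
\end{equation}

\begin{lem}\label{lem:con}
A smooth solution of \eqref{eq:gauge}--\eqref{eq:mat} with the given initial values and with $\cA$ near $\cA_B$ satisfies $\cT=\cR=\cC=0$.
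\end{lem}

\begin{proof}
By \eqref{eq:dp} and \eqref{eq:mat}, we have $\cW=0$ and $\cC=\bar\cC\,e^1\wedge n$, where $\bar\cC=\zeta^{-3}(p_{2;1}-p_{1;2})$ is smooth. On inserting \eqref{eq:reg} into \eqref{eq:Bi}, the singular terms cancel and we get
\begin{align*}
d\bar\cT^A&=-\omega^A{}_B\wedge\bar\cT^B-b\wedge\bar\cT^A+\bar\cR^A{}_B\wedge e^B+\bar\cR^A\wedge n+(e^A-\rho k^A)\wedge\bar\cT^2,\\
d\bar\cT^2&=k_A\wedge\bar\cT^A-\bar\cR^A\wedge e_A,\\
d\bar\cR^{01}&=(e^1-\rho k^1)\wedge\bar\cR^0-(e^0-\rho k^0)\wedge\bar\cR^1+k^1\wedge\bar\cT^0-k^0\wedge\bar\cT^1-DQ^{01},\\
d\bar\cR^A&=-\omega^A{}_B\wedge\bar\cR^B+b\wedge\bar\cR^A+k_B\wedge\bar\cR^{AB}-k^A\wedge\bar\cT^2-\zeta^{-1}DQ^{A2}.
\end{align*}
We have $\Theta_{AB},\Theta_{22}=O(\zeta^4)$, $\Theta_{A2}=O(\zeta^5)$ and $E^0\wedge E^1\wedge E^2=\zeta^{-4}e^0\wedge e^1\wedge n$. So by \eqref{eq:DQ}, $DQ^{01}$ and $\zeta^{-1}DQ^{A2}$ are linear in $(\bar\cT,\bar\cC)$ with coefficients bounded up to $\cI$. Likewise, the last identity in \eqref{eq:Bi} gives
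\begin{equation}\label{eq:C}
|e_0\bar\cC|\le C(|\bar\cC|+|\bar\cT|+|\bar\cR|).
\end{equation}

By \eqref{eq:rad}, the forms $\bar\cT,\bar\cR$ are multiples of $dt\wedge d\theta$. They vanish at $\rho=0$ because the connections in \eqref{eq:gauge} are flat. The four identities above are thus linear ordinary differential equations in $\rho$, and they give $|\bar\cT|+|\bar\cR|\le C|\bar\cC|_0$ at each time.

At $t=0$ the pull-back of $\cA$ equals $\cA^{(0)}$, since both solve the same radial equation. Hence $p$ pulls back to $d\phi_0$, and $\cC=dp-p_i\cT^i$ pulls back to zero. As $e_0$ is transversal to $\Sigma$, this means $\bar\cC=0$ at $t=0$. The field $e_0$ is tangent to $\cI$ and points outward at $\rho=\rho_0$, so its backward integral curves reach $\Sigma$. Now \eqref{eq:C} and Gronwall's inequality give $\bar\cC=0$, and then $\bar\cT=\bar\cR=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:loc}}
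\textit{1) Existence.} For $\cA$ near $\cA_B$, the system \eqref{eq:hyp} is symmetric hyperbolic and its normal coefficient on $\p B$ is positive. No boundary condition is needed. The linear problem with given $\cA$ is solved by extending the coefficients and data to $y\in\RR^2$. The solution on $B$ is unique, and hence equivariant.

By Lemma~\ref{lem:rad}, the coefficients are bounded in $H^N(\mathbb S^1\times B)$ in terms of the $H^N$ norm of $q$ at the same time. Their first derivatives are bounded in terms of $|q|_1$, and they are Lipschitz in $q$ with respect to $L^2$. These are the properties used in the standard iteration for quasilinear symmetric systems (cf.\ \cite{Ka}), which is bounded in $H^{10}$ and contracts in $L^2$. We obtain a unique local solution and the continuation criterion. Higher regularity persists by induction, since the $H^N$ estimates are linear in the top order norm. Time derivatives are recovered from the equation. The system is homogeneous in $q$, so $\|q\|_{10}\le C\varepsilon$ on $[0,2]$.

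By Lemma~\ref{lem:con}, all of \eqref{eq:def} vanish. The closed form $p=\rho P+\chi n$ pulls back to zero on $\cI$, so $p=d\phi$ with $\phi=\rho\bar\phi$. Thus \eqref{eq:E} and \eqref{eq:BC} hold, and the data are attained.

\smallskip
\textit{2) Geometric uniqueness.} We put an arbitrary solution of \eqref{eq:E} and \eqref{eq:BC} with the same data into our gauge. Orthonormalization starting from $\p_\rho$ gives smooth $e^A,b$ that extend those on $\Sigma$. The equations $\bar\cT=0$ determine $\omega$ and $k^A$ algebraically, also at $\rho=0$, so these are smooth too.

We may change this choice by a boost in the $01$-plane, by a rescaling of $\rho$, and by a Lorentz transformation with generators $\zeta l^A$ in the $A2$-planes. The first two clearly preserve smoothness. So does the third, since it acts infinitesimally by
\begin{gather*}
\dot e^A=l^An,\qquad \dot b=-l_Ae^A,\qquad \dot k^A=-dl^A-\omega^A{}_Bl^B+l^Ab,\\
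\dot\omega=l^0(e^1-\rho k^1)-l^1(e^0-\rho k^0),\qquad \dot P_A=l_A\chi,\qquad \dot\chi=-\rho l^AP_A .
\end{gather*}
Treat the four parameters as additional coordinates near zero. On the resulting seven-dimensional manifold, the transformed forms $\cA$ and $d\rho$ are a coframe. On its boundary, $\cA$ satisfies the Maurer--Cartan equations of $SL_2(\RR)\times SL_2(\RR)$.

By the Frobenius theorem, the inclusion of $\Sigma\cap\cI$ extends to a map of a short strip of $\cI$ into this boundary, under which $\cA$ pulls back to the flat connection in \eqref{eq:gauge}. We extend the map to $\rho>0$ by solving the ordinary differential equation which prescribes $\cA(\p_\rho)$ and $d\rho(\p_\rho)=1$. It is the inclusion on $\Sigma$. The pulled-back fields satisfy \eqref{eq:gauge} and \eqref{eq:rad}, so they agree with ours at $t=0$. In particular the map projects to a diffeomorphism near $\Sigma$, and the fields also satisfy \eqref{eq:mat}. Uniqueness in Step 1) finishes the proof. \qed

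\section{Crossing the Cauchy Horizon: Proof of Proposition \ref{prop:int}}\label{sec:int}

\begin{proof}
In Step 1) we build an approximate solution, and in Step 2) we write a symmetric hyperbolic system for its correction. Step 3) contains the positivity that determines the threshold for $\beta$. We solve the system in Step 4) and recover the full equations in Step 5).

Since $\beta/c=2a_+/a_-$, we can fix $M$ and $M'$ with
\[
N+\tfrac12<Mc<M'c<\beta,\qquad\text{so that}\quad \gamma:=a_-M'<2a_+ .
\]
In Steps 1) and 2), all $O$-estimates hold with all derivatives, for $x$ in a bounded interval.

\smallskip
\textit{1) The approximate solution.} Let $f_\gamma,\psi_\gamma$ be the polynomial parts given by Proposition~\ref{prop:exp}. After averaging over $O(2)$, they are polynomials in $u$ and $z^2$. Define $(g_\gamma,\phi_\gamma)$ from them by the first two formulas in \eqref{eq:FG}, and substitute
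\[
z=e^{\tau-c\vartheta},\qquad v=-e^{-\vartheta},\qquad u=xz^2/v .
\]
Each component becomes a finite sum of terms $e^{j\tau}c_j(\vartheta,x)$, with $j\in\mathbb Z$ and $c_j$ polynomial in $x$.

For $x_0\le x\le x_2$ these fields are periodic in $\vartheta$ and differ from $(g,\phi)$ by $O(e^{M'\tau})$. There they tend to $(g_B,0)$ as $\tau\to-\infty$. A polynomial that vanishes on an interval vanishes identically. Hence the fields are periodic for all $x$, and $(g_\gamma-g_B,\phi_\gamma)$ contains only terms with $j\ge1$.

It follows that the residuals of $(g_\gamma,\phi_\gamma)$ in \eqref{eq:E} are smooth functions of $(e^\tau,\vartheta,x)$ near $e^\tau=0$. Their Taylor coefficients in $e^\tau$ are polynomial in $x$, because $g_B^{-1}$ is. The coefficients of order less than $M'$ vanish on $[x_0,x_2]$, and therefore for all $x$. So the residuals are $O(e^{M'\tau})$ on both sides of $x=0$.

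Using a cut-off in $x$, let $(\hat g,\hat\phi)$ equal $(g_\gamma,\phi_\gamma)$ for $x\le x_0$ and $(g,\phi)$ for $x\ge x_1$. Then $(\hat g-g_B,\hat\phi)=O(e^T)$. Its residuals are $O(e^{M'T})$ and vanish for $x\ge x_1$.

\smallskip
\textit{2) The system for the correction.} Orthonormalize $(U,L-\Lb,S)$ with respect to $\hat g$, starting with $U$. Let $\hat E^i$ be the dual coframe, $\hat\Omega^{ij}$ its Levi-Civita forms, and $\hat p_i$ the components of $d\hat\phi$. We look for
\[
(E^i,\Omega^{ij},p_i)=(\hat E^i,\hat\Omega^{ij},\hat p_i)+w,
\]
where the one-forms in $w$ annihilate $U$. We represent these forms by their values on $L-\Lb$ and $S$. Then $E_0$ is a multiple of $U$. We impose
\begin{equation}\label{eq:sys}
\iota_U\cT=0,\qquad \iota_U\cR=0,\qquad p_{0;0}-p_{1;1}-p_{2;2}=0,\qquad p_{i;0}-p_{0;i}=0\quad(i=1,2).
\end{equation}
By Cartan's formula, the first two are transport equations along $U$. In the coordinates $(T,\vartheta,x)$ the system has the form
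\begin{equation}\label{eq:w}
(\sA^\mu(x)+\sA_1^\mu)\,\p_\mu w+(\sB(x)+\sB_1)\,w=F .
\end{equation}
Here $\sA^\mu\p_\mu+\sB$ is the linearization at $(g_B,0)$. The matrices $\sA_1^\mu,\sB_1$ are functions of the coordinates and of small $w$. They have bounded derivatives and are $O(e^T)$ at $w=0$. The source $F$ is $O(e^{M'T})$ and vanishes for $x\ge x_1$.

The principal part is symmetric and block diagonal. It equals $U$ on the components of the forms. On $(p_0,p_1,p_2)$, the operator $\sA^\mu\p_\mu$ is
\[
\begin{pmatrix}L+\Lb&\Lb-L&-S\\ \Lb-L&L+\Lb&0\\ -S&0&L+\Lb\end{pmatrix}.
\]
Thus $\sA^T>0$ on $[0,x_2]$, and $-\sA^x>0$ on $(0,x_2]$ by \eqref{eq:caus}. At $x=0$ the matrix $-\sA^x$ is nonnegative. Its kernel is spanned by the vector $w_*$ with $(p_0,p_1,p_2)=(1,-1,0)$ and all other entries zero.

\smallskip
\textit{3) Positivity.} We claim that there are $\Lambda,\delta>0$ such that the quadratic form of
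\begin{equation}\label{eq:pos}
M\sA^T-\Lambda\sA^x+\sB+j\,\p_x\sA^x
\end{equation}
is positive definite for all $x\in[-2\delta,x_2]$ and all real $j\in[-\frac12,N-\frac12]$. By compactness, it suffices to check this on $w_*$ at $x=0$. One then takes $\Lambda$ large and afterwards $\delta$ small.

We have $w_*\cdot\sA^\mu w_*=4L^\mu$. At $x=0$ we have $LT=c$ and $\p_x(Lx)=-1$. To find $w_*\cdot\sB w_*$, we subtract the equation for $p_1$ in \eqref{eq:sys} from that for $p_0$. On the background this gives the expression
\[
4(\nabla_Lp)(\Lb)-(\nabla_Sp)(S).
\]
The one-form corresponding to $w_*$ has $p(\Lb)=1$ and $p(L)=p(S)=0$, so $p=-2g_B(L,\cdot)$. Along $x=0$ the field $L$ equals the Killing field $Z$, and $S$ is tangent to this surface. Therefore $g_B(\nabla_SL,S)=0$ and, by \eqref{eq:caus} and \eqref{eq:in}, $\nabla_LL=-\frac12\nabla x=-L$. Hence $w_*\cdot\sB w_*=-4$. The value of \eqref{eq:pos} on $w_*$ is thus
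\[
4(Mc-1-j)\ge4\big(Mc-N-\tfrac12\big)>0,
\]
which proves the claim. We also take $\delta$ so small that $\sA^T>0$ and $Ux<0$ on $[-2\delta,x_2]$.

\smallskip
\textit{4) Solving from $T=-\infty$.} Choose a smooth $\xi\colon\RR\to[-2\delta,x_2]$ with $0\le\xi'\le1$, which is the identity on $[-\delta,x_1]$ and locally constant outside $[-2\delta,x_2]$. Replace $x$ by $\xi(x)$ in $\sA^\mu$ and $\sB$. Multiply $\sA_1^\mu,\sB_1,F$ by a cut-off that equals one on $[-\delta,x_1]$ and is supported in $(-2\delta,x_2)$. This defines \eqref{eq:w} for all $x\in\RR$. The positivity of \eqref{eq:pos} persists, since $j$ is merely replaced by $j\xi'$.

For a large integer $n$, let $w_n$ solve the system with source $(1-\varsigma(T+n))F$ and with $w_n=0$ for $T\le-n$. It is smooth and has compact support at each time. For $i+j+l\le N$ put
\[
W_{ijl}=e^{-MT+\Lambda x}\p_T^i\p_x^j\p_\vartheta^lw_n,\qquad
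\mathcal E(T)=\sum_{i,j,l}\epsilon^j\int W_{ijl}\cdot(\sA^T+\sA^T_1)W_{ijl}\,dx\,d\vartheta ,
\]
with a small constant $\epsilon>0$.

Differentiate \eqref{eq:w}, insert the weight, multiply by $W_{ijl}$ and integrate. The coefficients $\sA^\mu,\sB$ depend only on $x$. They contribute the form \eqref{eq:pos} on $W_{ijl}$, with $j-\frac12$ in place of $j$. They also contribute products of $W_{ijl}$ with terms of total order at most $N$ that have fewer than $j$ derivatives in $x$. These are absorbed if $\epsilon$ is small.

On the support of $\sA_1^\mu$ and $\sB_1$ the weight $e^{\Lambda x}$ is comparable to one. In the nonlinear commutators, all factors but one carry at most $N'\le N-2$ derivatives, so they are bounded by Sobolev embedding in two dimensions. As long as $\mathcal E\le1$ and $T$ is sufficiently negative, we obtain
\[
\mathcal E'+c_0\mathcal E\le C\big(e^T+e^{MT}\big)\mathcal E+Ce^{2(M'-M)T},
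\]
with $c_0,C>0$ independent of $n$. Hence there is $T_0$, independent of $n$, such that $w_n$ exists and $\mathcal E\le1$ for $T\le T_0$.

The source vanishes for $x\ge x_1$, and $-(\sA^x+\sA_1^x)>0$ at $x=x_1$. The $L^2$ energy estimate on $\{x\ge x_1\}$ therefore shows that $w_n=0$ there. A subsequence of $(w_n)$ converges weakly in $H^N_{\rm loc}$ and strongly in $C^1_{\rm loc}$. Its limit $w$ belongs to $H^N_{\rm loc}\subset C^{N-2}$, vanishes for $x\ge x_1$, and satisfies $|w|\le Ce^{MT}$ on $\cS$. It solves the unmodified system \eqref{eq:sys} on $\cS$.

\smallskip
\textit{5) The full equations.} By \eqref{eq:sys}, we have $\cW=0$, and $\iota_U$ annihilates $\cT$, $\cR$ and $\cC$. The fields are $C^2$, so \eqref{eq:Bi} and \eqref{eq:DQ} apply. Contracting these identities with $U$ gives a linear homogeneous system of ordinary differential equations for $(\cT,\cR,\cC)$ along $U$. Every backward integral curve of $U$ in $\cS$ reaches $x>x_1$, where these quantities vanish. So they vanish on all of $\cS$, including the part behind the Cauchy horizon.

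The closed form $p$ is exact for $x>x_1$, and hence on $\cS$. Thus $g=\eta_{ij}E^iE^j$ and the primitive $\phi$ of $p$ extend the exterior solution and solve \eqref{eq:E}. Finally, $g-g_B=O(e^T)$ because $M>1$.
\end{proof}

\end{document}
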